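\documentclass[11pt]{article}
\usepackage{geometry}
\usepackage{amsmath,amssymb,amsthm}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{definition}[theorem]{Definition}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{conjecture}[theorem]{Conjecture}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}

\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\G}{\Gamma}
\newcommand{\D}{\Delta}
\newcommand{\q}{\mathfrak{q}}
\newcommand{\fl}{\mathfrak{l}}
\newcommand{\fc}{\mathfrak{c}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\ve}{\varepsilon}
\newcommand{\vr}{\varrho}
\newcommand{\Eis}{\mathsf{E}}
\DeclareMathOperator{\Gal}{Gal}
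\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\ver}{ver}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\Fr}{Fr}
\DeclareMathOperator{\Frob}{Frob}
\DeclareMathOperator{\Sel}{Sel}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\coker}{coker}
\DeclareMathOperator{\Conj}{Conj}

\title{\sc The Main Conjecture of Noncommutative Iwasawa Theory for Elliptic Curves over Totally Real Pro-$p$ Extensions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Let $E$ be a semistable elliptic curve over $\Q$ and $p$ a prime of good ordinary reduction. We prove the noncommutative Main Conjecture for $E$ over every admissible pro-$p$ $p$-adic Lie extension of $\Q$. The hypotheses involve only $E$ and $p$, and for each $E$ they hold for a set of primes of density one. We first show that, for the maximal pro-$p$ Galois group of $\Q$, the congruences describing $K_1$ reduce to transfer congruences for cyclic extensions. We then prove these congruences for the $p$-adic $L$-functions of $E$ normalised by N\'eron periods. Finally we prove the commutative Main Conjecture for $E$ over every $p$-extension of $\Q$, with no restriction on ramification.
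\end{abstract}

\tableofcontents

\section{Introduction}

Coates, Fukaya, Kato, Sujatha and Venjakob \cite{CFKSV} formulated the Main Conjecture of noncommutative Iwasawa theory in order to study elliptic curves. Its analogue for the trivial motive over totally real fields turned out to be more accessible, and some of the first cases of that analogue were settled by Kakde \cite{Ka1}. In this paper we return to elliptic curves. We prove the conjecture for curves without complex multiplication over a class of towers which contains nonabelian ones of arbitrarily large dimension.

\subsection{Iwasawa theory for elliptic curves}

Let $E/\Q$ be an elliptic curve of conductor $N$ with N\'eron periods $\Omega_\pm$. Let $p$ be an odd prime of good ordinary reduction and $\alpha$ the unit root of $X^2-a_pX+p$. We fix an isomorphism $\mathbb C\cong\bar\Q_p$. Euler factors are formed with arithmetic Frobenius elements, and these correspond to uniformisers in class field theory.

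\begin{definition}
An admissible pro-$p$ extension is a Galois extension $F_\infty/\Q$ which contains the cyclotomic $\Z_p$-extension $\Q^{cyc}$, is ramified at finitely many primes, and whose Galois group $G$ is a pro-$p$ $p$-adic Lie group.
\end{definition}

Such a field is totally real. Put $H=\Gal(F_\infty/\Q^{cyc})$ and $\G=\Gal(\Q^{cyc}/\Q)$. The letter $S$ always denotes a finite set of rational primes containing the divisors of $pN$. Here we let it contain the primes which ramify in $F_\infty$. Let $X_S$ be the Pontryagin dual of the $p^\infty$-Selmer group of $E$ over $F_\infty$, with the local conditions above $S\setminus\{p\}$ omitted. For the ring of integers $\cO$ of a finite extension of $\Q_p$, let $\mathfrak S\subset\cO[[G]]$ be the Ore set of those $s$ for which $\cO[[G]]/\cO[[G]]s$ is finitely generated over $\cO[[H]]$. There is a connecting map
\[
\partial:K_1(\cO[[G]]_{\mathfrak S})\longrightarrow K_0(\cO[[G]],\cO[[G]]_{\mathfrak S}),
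\]
and elements of its source can be evaluated at Artin representations of $G$ (see \cite{CFKSV}).

Let $\nu$ be the unramified character of $\Q_p^\times$ with $\nu(p)=\alpha/\sqrt p$. For an Artin representation $\rho$ of $G_\Q$ of signature $(d^+,d^-)$ put
\[
L^*_S(\rho)=\gamma(\tfrac12,\rho_p\otimes\nu)^{-1}\,\frac{L_S(E,\rho,1)}{\Omega_+^{d^+}\Omega_-^{d^-}} .
\]
The subscript $S$ removes the Euler factors in $S$. The factor $\gamma$ is the local gamma factor for the standard additive character and the self-dual measure. For an even Dirichlet character $\chi$ of conductor $p^n>1$, its inverse is $\alpha^{-n}$ times the Gauss sum of $\bar\chi$. The following is the $S$-imprimitive form of the conjecture of \cite{CFKSV} and \cite{FK}, in the case $\mu=0$.

\begin{conjecture}[Main Conjecture]\label{mc}
The module $X_S$ is finitely generated over $\Z_p[[H]]$ and has finite projective dimension over $\Z_p[[G]]$. For some finite unramified $\cO$ there is an element $\cL_E\in K_1(\cO[[G]]_{\mathfrak S})$ such that
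\[
\partial(\cL_E)=[X_S\otimes\cO]\qquad\text{and}\qquad\cL_E(\rho)=L_S^*(\rho)
\]
for every Artin representation $\rho$ of $G$.
\end{conjecture}

\subsection{The commutative case and earlier work}

For $F_\infty=\Q^{cyc}$ this is Mazur's conjecture. We use it in the following form.

\begin{theorem}[Kato \cite{Kato}, Skinner--Urban \cite{SU}]\label{ksu}
Suppose that $p\ge5$, that $G_\Q\to GL(E[p])$ is surjective, and that $E[p]$ is ramified at a prime of multiplicative reduction. Then the Main Conjecture holds for $\Q^{cyc}$.
\end{theorem}

Wan \cite{Wan} extended the divisibility of Skinner and Urban to totally real fields in which $p$ is unramified, under further hypotheses. The layers of an admissible extension are wildly ramified at $p$, so this does not reach them.

In the noncommutative theory, the conjecture for the trivial motive was proved under the hypothesis $\mu=0$ by Ritter and Weiss \cite{RW} and by Kakde \cite{Ka2}. Bouganis and Venjakob \cite{BV} treated the division tower of a curve with complex multiplication, whose group has an open abelian subgroup. For curves without complex multiplication, some of the congruences implied by the conjecture have been obtained in false Tate extensions \cite{Bou,DW}.

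\subsection{The strategy}

We follow the plan of Burns and Kato which is explained in \cite{Ka1}. One proves the commutative Main Conjecture for all abelian subquotients, and then glues the resulting units by means of congruences. For an elliptic curve each part of this plan needs a new argument.

\emph{Gluing} (Section 3). We use all $p$-extensions of $\Q$, and not only those inside $F_\infty$. Class field theory then shows that transfer congruences for cyclic extensions suffice for every $G$. These are the congruences which Kakde found to suffice for his groups of special type.

\emph{Congruences} (Section 4). The $p$-adic $L$-function over a field $F$ is obtained by applying a Hecke operator to a product of two forms of weight one \cite{Hi1,Hi2}. The difficulty is to compare these operators for different $F$. We write them as determinants, using a presentation of a deformation ring whose generators and relations are permuted freely by the Galois group. Determinants of this kind are familiar from the theory of complete intersections. The comparison of $q$-expansions is the one used in \cite{RW,Ka1,Ka2}, and the use of fixed points is in the spirit of \cite{TV}.

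\emph{The commutative conjecture} (Section 5). The method of Bertolini and Darmon \cite{BD,Lo,Ne2} annihilates the Selmer group of a twist by $\chi$ with the product of the $L$-functions of all the powers of $\chi$. We isolate the correct factor, with the correct multiplicity, by letting tame characters act as additional variables. The auxiliary primes are chosen as in \cite{MR}, and the passage to the limit imitates Taylor--Wiles patching.

\subsection{Results proven in this paper}

From now on $E$ is semistable and we assume the following.
\begin{itemize}
\item[(H1)] $p\geq 11$ is a prime of good ordinary reduction and $a_p^2\not\equiv1\pmod p$.
\item[(H2)] There is a prime $\ell\mid N$ with $p\nmid(\ell^2-1)\ord_\ell(j_E)$.
\item[(H3)] ($\mu=0$) The cyclotomic $p$-adic $L$-functions of $E$, and of its twist by one odd quadratic character $\ve_0$ unramified at $p$, are nonzero modulo $p$.
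\end{itemize}
By theorems of Mazur and Serre, (H1) implies that $G_\Q\to GL(T_pE)$ is surjective. For fixed $E$, (H1) holds for a set of primes of density one and (H2) for all large $p$. Hypothesis (H3) holds for all large ordinary $p$ by a theorem of Geng and Zhai; see \cite[Introduction and Corollary 3]{PT}.

\begin{theorem}\label{main}
Under {\rm(H1)--(H3)}, the Main Conjecture holds for $E$ over every admissible pro-$p$ extension of $\Q$.
\end{theorem}

Let $\cG$ be the Galois group of the maximal pro-$p$ extension of $\Q$. We call a finite extension of $\Q$ inside that extension a \emph{$p$-field}.

\begin{corollary}\label{cor}
Assume {\rm(H1)--(H3)} and let $F$ be a $p$-field.
\begin{itemize}
\item[(i)] Mazur's Main Conjecture holds for $E$ over $F^{cyc}$, integrally and with N\'eron periods.
\item[(ii)] If $L(E/F,1)\ne0$, then the $p^\infty$-Selmer group of $E/F$ is finite and the $p$-part of the Birch and Swinnerton-Dyer formula holds.
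\item[(iii)] For an Artin representation $\rho$ of $\cG$, the Bloch--Kato Selmer group of $V_pE\otimes\rho$ is zero if and only if $L(E,\rho,1)\neq0$.
\end{itemize}
\end{corollary}

Our method needs totally real fields and does not apply to the tower $\Q(E[p^\infty])$. We make no claim that $\cL_E$ is unique.

\section{Algebraic Preliminaries}

A $p$-field $F$ is reached from $\Q$ by a chain of cyclic extensions of degree $p$, so $E$ is modular over $F$. The letter $L$ denotes either $F$ or $M=Fk$, where $k$ is an imaginary quadratic field unramified at $p$. The letter $\Sigma$ denotes a finite set of places of $F$ containing those above $p$. We write $A_{L,\Sigma}$ for the Galois group of the maximal abelian pro-$p$ extension of $L$ unramified outside $\Sigma$.

For an Artin representation $\vr$ of $G_L$ we define $L_\Sigma^*(\vr)$ by inducing to $\Q$ and removing the Euler factors in $\Sigma$. Its factor at $p$ is $\prod_{v\mid p}\gamma(\frac12,\vr_v\otimes\nu_v)^{-1}$, up to a sign depending only on $L$.

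\subsection{Selmer complexes}

Put $T=T_pE$, with ordinary filtration $T^+\subset T$. Let $R$ be a complete noetherian local $\Z_p$-algebra with finite residue field. Let $\phi:G_L\to1+\fm_R$ be a character unramified outside $\Sigma$, possibly multiplied by a quadratic character of $G_\Q$ unramified at $p$.

Let $C_\Sigma(\phi)$ be the Selmer complex \cite{Ne1} of $T\otimes\phi$ with the following local conditions: $T^+$ above $p$, no condition at the other places of $\Sigma$, and the unramified condition elsewhere. By (H1), the groups $H^0(L_v,(T/T^+)\otimes\phi/\fm_R)$ and $H^2(L_v,T^+\otimes\phi)$ vanish for $v\mid p$. Moreover $E[p]$ is irreducible over $L$ and the Euler characteristic is zero. So $C_\Sigma(\phi)$ is represented by a square matrix $R^r\to R^r$ in degrees $1,2$, compatibly with change of $R$. We denote its determinant, which is defined up to a unit, by $f_\Sigma(\phi)$. For the tautological character of $A_{L,\Sigma}$ we write $f_{L,\Sigma}$.

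Adding a place $v$ to $\Sigma$ multiplies $f_\Sigma(\phi)$ by the same Euler polynomial as it does $L^*_\Sigma(\phi)$. At a good place this polynomial is
\[
1-a_v\delta/Nv+\delta^2/Nv,\qquad\delta=\phi(\Frob_v).
\]
Global duality gives an exact sequence
\begin{equation}\label{pt}
0\to\Sel^0_\Sigma(\phi)^\vee\to H^2(C_\Sigma(\phi))\to\bigoplus_{v\in\Sigma,\ v\nmid p}H^2(L_v,T\otimes\phi)\to0 .
\end{equation}
Here $\Sel^0_\Sigma(\phi)\subset H^1(L,(T\otimes\phi)^\vee(1))$ is defined by the dual local conditions. In particular its classes are trivial at the places of $\Sigma$ prime to $p$.

Let $\cG_S$ be the largest quotient of $\cG$ unramified outside $S$. The same construction gives a square matrix $\Phi_S$ over $\Z_p[[\cG_S]]$ which specialises to $C_S(\rho)$ for every representation $\rho$ of $\cG_S$ \cite[1.6.5]{FK}. Over $\Z_p[[G]]$ it is a presentation matrix of $X_S$.

If $F$ is unramified outside $S$, we take $f_{F,S}$ to be the determinant obtained from $\Phi_S$ by restricting to the subgroup fixing $F$ and abelianising. The reduction modulo $p$ of $\Ind_F^\Q1$ is unipotent. Hence, up to units,
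\begin{equation}\label{power}
f_{F,S}\equiv f_{\Q,S}^{[F:\Q]},\qquad f_{M,S}\equiv f_{k,S}^{[F:\Q]}\pmod p
\end{equation}
after projection to $A_{\Q,S}$ and $A_{k,S}$ respectively. By (H3) and Theorem \ref{ksu}, $f_{F,S}$ has nonzero image in $\F_p[[\G]]$.

\subsection{Auxiliary primes}

Fix $L$ and a set $S$. Let $K_m$ be generated over $L(\mu_{p^m})$ by the $p^m$-th roots of all $a\in L^\times$ whose valuations outside $S$ are divisible by $p^m$. Let $\Omega$ be the compositum of $L^{ab}$ and all the $K_m$, and put $\Omega'=\Omega(E[p^\infty])$.

\begin{lemma}\label{aux}
{\rm(i)} Let $\q$ be a prime not above $S$ which splits completely in $K_m$. Then there is a homomorphism $G_L\to\Z/p^m$ which is surjective on inertia at $\q$, unramified elsewhere, and trivial on the decomposition groups above $S$.

{\rm(ii)} The largest pro-$p$ extension of $L$ in $\bigcup K_m$ is $L^{cyc}$.

{\rm(iii)} The group $G_\Omega$ maps onto $SL(T)$. For every character $\phi$, restriction of $H^1(L,T\otimes\phi)$ to $\Omega'$ is injective.
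\end{lemma}

\begin{proof}
By global duality the obstruction in (i) is the localisation at $\q$ of the classes of the elements $a$, and this is trivial. For (ii), note that $\mu_p\not\subset L$. So an element of order prime to $p$ acts on $\Gal(K_m/L(\mu_{p^m}))$ by a scalar different from $1$. For (iii), $\Omega/L$ is solvable and $SL_2(\Z_p)$ is perfect. The central element $-1$ of $\Gal(\Omega'/L)$ then kills the cohomology of that group.
\end{proof}

We call a rational prime $q\nmid pN$ \emph{harmless} if $\Frob_q$ has neither $1$ nor $-1$ as an eigenvalue on $E[p]$. All the Euler polynomials above a harmless prime are units. By (iii), there are primes $\q$ as in (i) which have degree one and lie over harmless primes.

\subsection{Congruences from fixed points}

Let $\cO$ be unramified over $\Z_p$ with Frobenius $\Fr$. On a group ring, $\Fr$ acts on the coefficients. Let $\D\neq1$ be a cyclic $p$-group and $s\in\D$ an element of order $p$.

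Let $X$ be a $\D$-set, and let $a:X\to\cO$ and $a_1:X^s\to\cO$ be invariant functions. We write $a\sim a_1$ if
\[
a(x)\equiv\Fr a_1(x)\pmod{|\D_x|}\qquad\text{for all }x\in X^s,
\]
where $\D_x$ is the stabiliser. This relation has three elementary properties.
\begin{itemize}
\item It is preserved by products and by pullback.
\item For finitely supported functions it is preserved by summing over the fibres of an equivariant map. Indeed, points outside $X^s$ have trivial stabiliser.
\item It holds if, for all $x\in X^s$, we have $a(x)=a_1(x)^p$ and $a_1(x)$ is a $|\D_x|/p$-th power. Indeed, $c^{p^j}\equiv\Fr(c)^{p^{j-1}}\pmod{p^j}$.
\end{itemize}
If $X$ is a group, then $a\sim a_1$ says that $a\equiv\Fr a_1$ modulo $\Tr_\D\cO[X]$.

Let $W$ be a monoid mapping onto $\D$ with commutative kernel $A$, and suppose that each $\sigma\in\D$ has an invertible lift $\tilde\sigma$. Let $W_1$ be the preimage of $\langle s\rangle$, and $\ver:W_1^{ab}\to A$ the transfer. For groups, the next lemma is the cyclic case of the M\"obius--Wall congruence of \cite{RW}.

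\begin{lemma}\label{wall}
Let $\Phi$ be a square matrix over $\cO[W]$. Let $d\in\cO[A]$ and $d_1\in\cO[W_1^{ab}]$ be its determinants after restriction of scalars to $A$ and to $W_1$. Then $d\sim\ver d_1$.
\end{lemma}

\begin{proof}
A term in the expansion of $d$ assigns to each pair $(\sigma,i)$ an index $j$ and an element $w$ in the support of $\Phi_{ij}$, in such a way that $(\sigma,i)\mapsto(\sigma\bar w,j)$ is a permutation. Its value is the product of the sign, the chosen coefficients and the element $\prod\tilde\sigma w(\widetilde{\sigma\bar w})^{-1}$ of $A$.

The group $\D$ acts on the terms by translating $\sigma$, and the map from terms to $A$ is equivariant. The terms fixed by $s$ correspond to the terms of $d_1$. Under this correspondence the element of $A$ is the transfer, and the signed coefficient is raised to the $p$-th power because $p$ is odd. If the term has stabiliser $\D_x$, its coefficient in $d_1$ is a $|\D_x|/p$-th power.
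\end{proof}

\begin{lemma}\label{cancel}
Let $A$ be a finitely generated $\Z_p[\D]$-module with a nonzero invariant homomorphism to $\G$. Suppose that $b\in\cO[[A]]^\D$ has nonzero image in $(\cO/p)[[\G]]$. Then multiplication by $b$ is injective on $\cO[[A]]^\D/\Tr_\D\cO[[A]]$, and also on $(\cO/p)[[A]]$.
\end{lemma}

\begin{proof}
By passing to a limit we may assume that $A\to\G$ has finite kernel. Choose a subgroup $\G'\cong\Z_p$ of $A^\D$. Both modules are direct sums of modules of the form $\cO[[\G']]/p^j$. In $\cO[[A]]^\D$ the element $b$ divides its norm to $\cO[[\G']]$, and this norm is prime to $p$.
\end{proof}

\section{Computation of $K_1$}

\begin{definition}
Let $G$ be a finite $p$-group. A coherent family on $G$ is a homomorphism $u$ from the virtual characters of $G$ to $\bar\Q_p^\times$ with the following two properties, for some finite unramified $\cO$.

{\rm(C1)} For each subgroup $U$ there is $u_U\in\cO[U^{ab}]^\times$ with $\chi(u_U)=u(\Ind_U^G\chi)$ for all characters $\chi$ of $U^{ab}$.

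{\rm(C2)} Suppose that $U$ is normal in $W\subset G$, that $W/U$ is cyclic and nontrivial, and that $U_1/U$ is its subgroup of order $p$. Then
\[
u_U\equiv\Fr\ver(u_{U_1})\pmod{\Tr_{W/U}\cO[U^{ab}]}.
\]
\end{definition}

For $x\in\cO[G]^\times$, the family $\rho\mapsto\det\rho(x)$ is coherent by Lemma \ref{wall}. For Galois groups there is the following converse.

\begin{theorem}\label{k1}
Every finite quotient $G$ of $\cG$ is a quotient of a finite quotient $G'$ of $\cG$ with the following property. If $u$ is a coherent family on $G'$, then there is $x\in\cO[G]^\times$ with $u(\rho)=\det\rho(x)$ for all representations $\rho$ of $G$. Here $\cO$ may be any unramified ring containing the coefficients of the $u_U$ for $U\subset G$.
\end{theorem}

\begin{proof}
\emph{Choice of $G'$.} Let $U$ be normal in $W$, both open in $\cG$. Then the transfer maps $W^{ab}$ onto $(U^{ab})^{W}$, because $G_\Q$ has strict cohomological $p$-dimension two \cite[3.6.4, 10.2.3]{NSW}. By compactness we can therefore choose $G'$, with $V=\ker(G'\to G)$, so that the following holds. Whenever $V\subset U\lhd W\subset G'$ and $U/V$ is cyclic, the image of $(U^{ab})^W$ in $U/V$ lies in the image of $\ver(W^{ab})$.

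\emph{Cells.} To $g\in G'\setminus V$ attach the pair $(U,a)$, where $U=\langle g\rangle V$ and $a$ is the image of $g$ in $U^{ab}$. The \emph{cell} of $(U,a)$ consists of the elements whose pair is conjugate to $(U,a)$. The preimage of a nontrivial conjugacy class of $G$ is a disjoint union of cells.

Let $W$ be the stabiliser of $(U,a)$ in $G'$. The group $U/V$ is central in $W/V$, so the transfer from $W/V$ to $U/V$ is the $[W:U]$-th power map. By the choice of $G'$, a generator of $U/V$ is such a power. Hence \emph{$W/V$ is cyclic}.

\emph{The integral logarithm.} Define $l\in\cO[1/p][\Conj G']$ by $\operatorname{tr}\rho(l)=\log u(\rho)$. Put $m=l-\frac1p\Psi(l)$, where $\Psi(c[g])=\Fr(c)[g^p]$. We claim that the sum of the coefficients of $m$ over a cell is integral.

The characteristic function of the cell is $[W:U]^{-1}\Ind_U^{G'}1_a$. Suppose that $x^p$ has the pair $(U,a)$. Then $x\in W$, and $x\notin U$ because $x^p$ generates $U/V$. So there is no such $x$ if $W=U$. If $W\ne U$, these $x$ are exactly the elements of $U_1$ with $\ver(x)=a$. In that case the set of $p$-th roots of the cell has characteristic function $[W:U_1]^{-1}\Ind_{U_1}^{G'}1_{\ver^{-1}(a)}$.

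Thus the sum in question is $[W:U]^{-1}$ times the coefficient of $a$ in $\log(1+t)$, where
\[
1+t=u_U/\Fr\ver(u_{U_1})\quad\text{if }W\neq U,
\]
and $1+t$ is $u_U$ divided by a root of unity if $W=U$. In both cases $t$ is topologically nilpotent and is a trace from $\D=W/U$.

Write $t$ as a sum of monomials indexed equivariantly by a free $\D$-set $Y$. The coefficient of $a$ in $t^n$ is a sum over those $n$-tuples in $Y$ whose product is $a$. Let $Z$ be the Sylow $p$-subgroup of the group of cyclic shifts. Then $Z\times\D$ acts on these tuples and preserves their weights.

This action is free. If a tuple is fixed by an element of order $p$ with nontrivial shift, then its product has a $p$-th power as image in $U/V$, whereas $a$ generates $U/V$. An element with trivial shift has no fixed point because $Y$ is free. So the coefficient of $a$ in $t^n$ is divisible by $n|\D|$, and the claim follows.

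\emph{Conclusion.} The sum of all the coefficients of $m$ is $\log u(1)-\frac1p\Fr\log u(1)$, which is integral. Hence the image of $m$ on $\Conj G$ is integral. Its coefficients lie in the ring $\cO$ of the statement, and its image on $G^{ab}$ is the integral logarithm of $u_G$.

By the theorem of Oliver and Taylor \cite[Theorem 6.6]{Ol}, the cokernel of the integral logarithm $\cO[G]^\times\to\cO[\Conj G]$ is the same for $G$ as for $G^{ab}$. So the image of $m$ is the integral logarithm of some $x\in\cO[G]^\times$. Since $1-\Psi/p$ is injective, the coherent family $w=u/\det x$ on $G$ takes values in roots of unity. By Higman's theorem each $w_U$ is a root of unity in $\cO$ times an element of $U^{ab}$.

Modify $x$ so that $w_G=1$. If $w_{U_1}=1$ and $U$ has index $p$ in $U_1$, then (C2) shows that the coefficient of the identity in $w_U$ is $1$ modulo $p$. So $w_U=1$. By induction $w=1$.
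\end{proof}

\section{The $p$-adic $L$-functions and their Congruences}

In this section $\ve$ denotes any odd quadratic character of $G_\Q$ unramified at $p$.

\begin{theorem}\label{analytic}
{\rm(i)} For a suitable finite unramified $\cO$ there are elements
\[
\cL_{F,\Sigma},\ \cL^\ve_{F,\Sigma}\in\cO[[A_{F,\Sigma}]],\qquad\cL_{M,\Sigma}\in\cO[[A_{M,\Sigma}]]
\]
whose values at characters $\chi$ and $\phi$ of finite order are $L^*_\Sigma(\chi)$, $L^*_\Sigma(\chi\ve)$ and $L_\Sigma^*(\phi)$.

{\rm(ii)} Let $F'/F$ be a cyclic extension of $p$-fields with group $\D\ne1$, and let $F_1$ be the intermediate field with $[F':F_1]=p$. If $F'$ and $\ve_0$ are unramified outside $S$, then
\[
\cL_{F',S}\equiv\Fr\ver(\cL_{F_1,S})\pmod{\Tr_\D\cO[[A_{F',S}]]}.
\]
\end{theorem}

By Artin formalism, part (i) implies the analogue of \eqref{power} for the elements $\cL$.

\subsection{Rankin--Selberg integrals}

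Let $S$ contain the primes which ramify in $F$, in $\ve$ or in $k$. Let $\vr$ be either $\chi_1\oplus\chi_2\ve$ or $\Ind_M^F\phi$, where the characters have $p$-power order and are unramified outside $S$. Put $\omega=\det\vr$. Let $\pi_\vr$ and $\Pi$ be the automorphic representations of $GL_2/F$ attached to $\vr$ and to $E$.

For a holomorphic form $g$ of parallel weight $\kappa$ and a finite idele $y$, put
\[
a(g,y)=|y|^{-\kappa/2}W_g(\operatorname{diag}(y,1)),
\]
where $W_g$ is the finite part of the Whittaker function for the standard additive character $\psi$. Hida's ordinary projector $e$ satisfies $a(eg,1)=\lim_ma(g,p^{m!})$, where $p$ is regarded as an idele supported above $p$. Write $F_q=F\otimes\Q_q$, with ring of integers $O_q$. Fix a large integer $n$, and an open subgroup $U\subset O_p^\times$ containing the roots of unity of order prime to $p$.

Let $h\in\pi_\vr$ be the form of weight one which is spherical outside $S$ and for which the local factors of $a(h,y)$ in $S$ are
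\[
1_{O_q^\times}(y)\quad(q\ne p),\qquad\omega_p(y)1_U(y).
\]
Let $\Eis$ be the Eisenstein series of weight one and central character $\omega^{-1}$ which is spherical outside $S$ and is attached in $S$ to the Schwartz functions
\[
1_{q^nO_q}(x)\,\omega_q^{-1}(y)1_{O_q^\times}(y)\quad(q\neq p),\qquad\omega_p^{-1}(x)1_{O_p^\times}(x)\,1_{O_p}(y).
\]
Take the Fourier transform in the second variable and scale $\Eis$ by a constant independent of $\vr$. The local factors of $a(\Eis,y)$, for integral $y$, are then
\begin{equation}\label{eis}
\sum_{j=0}^{\ord_vy}\omega(\varpi_v)^{-j}\ \ (v\notin S),\qquad\sum_z\omega_q(z)^{-1}\psi_q(-z)\ \ (q\in S\setminus\{p\}),\qquad\omega_p(y)^{-1}.
\end{equation}
Here $z$ runs over the classes in $F_q^\times/(1+q^nO_q)$ with $q^nz\in O_q$ and $y\in q^nzO_q$.

If $p$ divides $y_p$, the constant terms do not contribute to the product, and
\begin{equation}\label{prod}
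a(h\Eis,y)=\sum_{\beta+\beta'=1,\ \beta,\beta'\gg0}a(h,\beta y)\,a(\Eis,\beta'y).
\end{equation}
This is a finite sum of values of $(\chi_1,\chi_2)$, or of $\phi$, at group elements, each multiplied by a root of unity of order prime to $p$.

\begin{proposition}\label{rankin}
Let $\mathrm{pr}_\Pi$ be the projection to the $\Pi$-isotypic part. Then
\[
a(e\,\mathrm{pr}_\Pi(h\Eis),1)=\pm c\,\vol(U)\,L_S^*(\vr),
\]
where $c\ne0$ is independent of $\vr$ and $U$, and the sign depends only on $\ve$ or $k$. For $F=\Q$ and $\vol(\Z_p^\times)=1$, the constant $c$ is a $p$-adic unit times $\pi\Omega_+\Omega_-/L_{S\setminus\{p\}}(1,\ad\Pi)$.
\end{proposition}

\begin{proof}
This is Hida's computation \cite{Hi1,Hi2}; we give the local steps in the Kirillov model. Unfold $\Eis$ and compare with the Petersson product. Up to a constant, $\mathrm{pr}_\Pi(h\Eis)$ is $L_S(E/F,\vr,1)/L_S(1,\ad\Pi)$ times a vector which is spherical outside $S$. Its component $\tau_v$ at $v\in S$ is characterised by the property that $\int W(y)\tau_v(-y)d^\times y$ is the local Rankin--Selberg integral, for every $W\in\Pi_v$.

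At $v\nmid p$, the Schwartz function confines the integral to matrices whose bottom row lies in $q^nO_v\times O_v^\times$. Since $n$ is large, $\tau_v$ is a constant times $1_{O_v^\times}$. One value of $n$ serves for all $\vr$, because characters of $p$-power order are tame at $v$.

At $v\mid p$ we need the coefficient $A(\tau_v)$ of $\nu_v(y)|y|^{1/2}$ as $y\to0$. By uniqueness of trilinear forms \cite{Pr}, it is proportional, for all local data, to
\[
J=\int W_h(y)W_\Eis(-y)\nu_v^{-1}(y)|y|^{-1/2}d^\times y .
\]
To find the ratio, let $w$ be the Weyl element. Choose $W_h$ such that $wW_h$ has compact support, and replace $1_{O_p}(y)$ by the characteristic function of a small ideal. Then $(w\tau_v)(y)$ is a constant times $|y|^{-1/2}(wW_h)(y)$. Taking a residue in the local functional equation of $\Pi_v$ shows that $A(\tau_v)$ is a constant times $\int(w\tau_v)(y)\nu_v(y)|y|^{1/2}d^\times y$. The local functional equation of $\pi_{\vr,v}$ turns this into a constant times $\pm\gamma(\frac12,\vr_v\otimes\nu_v)^{-1}J$. For our data, the integral $J$ taken over $F_p^\times$ equals $\pm\vol(U)$.

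For $F=\Q$, the volume factors $(1+q^{-1})^{-1}$ cancel against those in the Petersson product. Once the Euler factor of $L(1,\ad\Pi)$ at $p$ is restored, the remaining constant at $p$ is $(1-p\alpha^{-2})^{-1}(1-\alpha^{-2})^{-1}$. This is a unit by (H1).
\end{proof}

\begin{remark}\label{bounded}
On the ordinary forms of fixed level, a nonzero multiple of $\mathrm{pr}_\Pi$ is an integral Hecke operator. So \eqref{prod} shows that the numbers $L^*_S(\vr)$ are interpolated by a constant multiple of an integral measure. The same holds for $L_\Sigma^*(\vr)$ with any $\Sigma$. In that case one uses new vectors at the places of $S\setminus\Sigma$, where the local integral is a constant times the full Euler factor.
\end{remark}

\subsection{An equivariant presentation of deformation rings}

Let $\cR_F$ be the universal ring for deformations of $E[p]|_{G_F}$ which are unramified outside $S$, have cyclotomic determinant, and at each $v\mid p$ preserve a line lifting $T^+/p$. Such a line is unique. The characters on the quotient lines give a homomorphism $\delta:O_p^\times\to\cR_F^\times$. Put
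\[
\cR_{F,U}=\cR_F/(\delta(u)-1:u\in U).
\]

Let $F'/F$ be a cyclic extension of $p$-fields unramified outside $S$, with group $\D$, possibly trivial. The ring $\cR_{F'}$ is generated by traces. So there are primes $\q_1,\dots,\q_r$ of $F'$ outside $S$, lying over distinct primes of $F$ which split completely in $F'$, such that
\[
B=\Z_p[[x_{i,\sigma}:1\le i\le r,\ \sigma\in\D]]\longrightarrow\cR_{F'},\qquad x_{i,\sigma}\mapsto\operatorname{tr}(\Frob_{\sigma\q_i})-a_{\q_i},
\]
is surjective. This map is $\D$-equivariant, and $x=0$ is the point given by $T$.

Put $d=[F:\Q]$. By the normal basis theorem we can choose the subgroup $U'$ for $F'$ so that its pro-$p$ part is free of rank $d$ over $\Z_p[\D]$.

\begin{lemma}\label{pres}
The kernel of $B\to\cR_{F'}$ is generated by the $\D$-orbits of $r-d$ elements. Hence the kernel of $B\to\cR_{F',U'}$ is generated by the orbits of $r$ elements $y_1,\dots,y_r$.
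\end{lemma}

\begin{proof}
Let $H^i(F)$ be the cohomology of the fibre of
\[
R\G(G_{F,S},\ad^0)\to\bigoplus_{v\mid p}R\G(F_v,\ad^0/\mathfrak b),
\]
where $\ad^0$ is the trace zero adjoint of $E[p]$ and $\mathfrak b$ is the stabiliser of the line. Let $h^i$ be its dimension. Then $h^0=h^3=0$, and the Euler characteristic formulas give $h^1-h^2=2d-d=d$. Also $H^1(F')^\D=H^1(F)$.

The universal representation of $G_{F'}$ extends to a semilinear action of $G_F$ on $\cR_{F'}^2$. Indeed, by Schur's lemma each element of $G_F$ has a unique semilinear intertwiner which lifts its action on $E[p]$ and has cyclotomic determinant. By uniqueness, this action respects the lines.

Let $J$ be the kernel of $B\to\cR_{F'}$. An invariant linear form on $J/\fm_BJ$ defines an equivariant extension $B'$ of $\cR_{F'}$ by $\F_p$. The obstruction to lifting the semilinear action to $B'$, together with its determinant and its lines, lies in $H^2(F)$. It depends linearly on the form.

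If the obstruction vanishes, universality gives an equivariant section $\cR_{F'}\to B'$. The two resulting maps $B\to B'$ differ by an invariant derivation $B\to\F_p$, whose restriction to $J$ is the given form. The invariant derivations form a space of dimension $r$, and those which vanish on $J$ form $H^1(F')^\D$. So the space of invariant forms has dimension at most $h^2+r-h^1=r-d$. Now apply Nakayama's lemma.
\end{proof}

Write $\sigma y_i=\sum b_{(i,\sigma),(j,\tau)}x_{j,\tau}$ with an equivariant matrix $b$, and put
\[
t'=\det b\in B .
\]
By Cramer's rule, $t'$ annihilates every $x_{j,\tau}$ in $\cR_{F',U'}$.

Suppose that $\D\neq1$. The largest quotient of $\cR_{F'}$ on which $s$ acts trivially is $\cR_{F_1}$, because over it the semilinear action becomes linear on $G_{F_1}$. So identifying $x_{i,\sigma}$ with $x_{i,s\sigma}$ gives a presentation of the same kind for $\cR_{F_1,U_1}$, where $U_1=N_{F'/F_1}U'=(U')^s$. Let $t_1$ be the corresponding determinant.

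\subsection{Proof of the congruences}

\begin{proof}[Proof of Theorem \ref{analytic}]
\emph{Step 1: an integral measure.} Let $x_{i,\sigma}$ act on modular forms over $F'$ as $T_{\sigma\q_i}-a_{\q_i}$. The forms $e(h\Eis)$ have bounded level, so only finitely many eigensystems occur in them. After adding primes $\q_i$, we may assume that each of these on which every $x_{i,\sigma}$ is a nonunit has residual representation $E[p]$. We may assume the same over $F_1$, since $E[p]|_{G_{F'}}$ has only one extension to $G_{F_1}$.

Such an eigensystem is cuspidal and nearly ordinary, and its Galois representation defines a point of $\cR_{F',U'}$ \cite{Hi3}. At that point $t'$ vanishes, unless the eigensystem is that of $\Pi$.

Truncate the entries of $b$ in degree $m$ and multiply them by $\prod_{i,\sigma}(1-x_{i,\sigma}^{m!})$. Let $t'_m$ be the determinant of the resulting polynomial matrix. On the forms $e(h\Eis)$ the operators $t'_m$ converge to $t'(0)\,\mathrm{pr}_\Pi$. By \eqref{prod}, the limit
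\[
\lambda_{F'}=\lim_m a\big(t'_m(h\Eis),p^{m!}\big)
\]
is an integral measure on $A_{F',S}\times A_{F',S}$, or on $A_{F'k,S}$. By Proposition \ref{rankin} it interpolates $\pm c_{F'}L_S^*(\vr)$, where
\[
c_{F'}=c\,\vol(U')\,t'(0).
\]

Up to a unit, $c_{F'}$ is independent of the presentation and of $U'$. Indeed, $t'(0)$ is a Jacobian determinant, so it generates the Fitting ideal of the cotangent module of $\cR_{F',U'}$ at $T$. Shrinking $U'$ multiplies this determinant by the index. Taking $\D=1$ defines $c_F$ for every $F$. At this stage we do not know that it is nonzero.

\emph{Step 2: the congruence for $\lambda$.} Take $\vr=\chi_1\oplus\chi_2\ve_0$, and form $\lambda_{F_1}$ with the truncations $t_{1,m}$ of $t_1$ obtained by identifying variables. We claim that
\begin{equation}\label{lam}
\lambda_{F'}\equiv\Fr\ver(\lambda_{F_1})\pmod{\Tr_\D}.
\end{equation}
Apply Lemma \ref{wall} to the semidirect product of $\D$ with the monoid of monomials in the $x_{i,\sigma}$. It shows that the coefficients of $t'_m$ and of $t_{1,m}$ are related by $\sim$.

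Now expand each monomial in the Hecke operators $T_\fa$, where $\fa$ is a product of the primes $\sigma\q_i$. The transition coefficient is a product over $(i,\sigma)$ of integers which depend only on $i$ and on the two exponents. So the transition coefficients are related by $\sim$, and hence so are the coefficients of the $T_\fa$.

We have $a(T_\fa g,p^{m!})=a(g,\fa p^{m!})$. By \eqref{eis} and \eqref{prod}, $a(h\Eis,\fa p^{m!})$ is a sum over tuples consisting of $\beta$, two ideals prime to $S$, and the classes $z$. Each tuple contributes a group element times a root of unity of order prime to $p$. As $\fa$ varies, $\D$ acts on these tuples.

The tuples fixed by $s$ are exactly those for $F_1$. This follows from three facts: $(U')^s=U_1$; the extension is unramified outside $S$; and $1+q^nO_q$ is a pro-$q$ group. For a fixed tuple the root of unity is raised to the $p$-th power. The group element is replaced by its transfer, since transfer corresponds to the inclusion of ideles. The rules for $\sim$ now give \eqref{lam}.

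\emph{Step 3: $c_F$ is a unit.} For $F=\Q$, the theorem of Wiles and Taylor--Wiles and Hida's formula show that the cotangent module has order $L_{S\setminus\{p\}}(1,\ad\Pi)/(\pi\Omega_+\Omega_-)$ up to a unit \cite{Wi,DFG}. Here the ordinary and flat conditions agree by (H1). So $c_\Q$ is a unit by Proposition \ref{rankin}.

We prove the following two statements by induction along a chain of cyclic extensions of degree $p$.
\begin{itemize}
\item[(a)] The constant $c_F$ is a unit.
\item[(b)] On characters of $\G$, the numbers $L_S^*(\chi)$ and $L_S^*(\chi\ve_0)$ for $F$ are interpolated by elements of $\cO[[\G]]$ which are nonzero modulo $p$.
\end{itemize}
For $\Q$, statement (b) is (H3). Given (a) and (b) for $F$, project one variable of $\lambda_F$ to $\G$. This shows that $\cL_{F,S}$ and $\cL_{F,S}^{\ve_0}$ exist and are integral.

Now let $F'/F$ be cyclic of degree $p$. By Artin formalism the $L$-values for $F'$ at characters coming from $F$ are interpolated by the norms of these two elements. This gives (b) for $F'$. By \eqref{lam}, the image of $\lambda_{F'}$ on $\G\times\G$ is nonzero modulo $p$. Comparing with (b), we get (a) for $F'$.

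\emph{Step 4: part (i).} The constant $c_F$ does not depend on $\vr$. So $\cL_{M,S}$ and $\cL_{F,S}\otimes\cL^\ve_{F,S}$ are integral, and then (b) shows that $\cL_{F,S}^\ve$ is integral.

For general $\Sigma$, choose $S$ containing the primes below it. Remark \ref{bounded} and (b) give the required elements with bounded denominators. They become integral after multiplication by Euler polynomials. These polynomials are not zero divisors modulo $p$, because Frobenius elements have infinite order in $\G$. This proves (i).

\emph{Step 5: part (ii).} Apply Lemma \ref{wall} to $\cL_{F,S}$ and to $\cL_{F,S}^{\ve_0}$, with $W$ running over the finite quotients of $A_{F,S}$. It shows that the desired congruence holds modulo $|\D|$ after projection to $\G$, both for $\cL$ and for $\cL^{\ve_0}$. Projecting \eqref{lam} to $\G\times\G$ therefore gives $c_{F'}\equiv\Fr c_{F_1}\pmod{|\D|}$, where the signs have been absorbed in the constants. Finally, project only the second variable of \eqref{lam} to $\G$, and cancel the factor $c_{F'}\cL^{\ve_0}_{F',S}$ by Lemma \ref{cancel}.
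\end{proof}

\begin{remark}\label{rational}
An automorphism which acts on $\mu_{q^\infty}$ by $a\in\Z_q^\times$ multiplies the middle sum in \eqref{eis} by $\omega_q(a)$. So $q$-power roots of unity are not needed in $\cO$ for a family in which $\omega$ is unramified above $q$. By Step 3, $c_F$ lies in a ring depending only on $\ve_0$. In particular, anticyclotomic ramification at new primes does not enlarge the ring of coefficients of $\cL_M$.
\end{remark}

\section{The Commutative Main Conjecture over $p$-fields}

In this section $F$ is unramified outside $S$. We allow $\cO$ to be ramified, enlarge it when necessary, and write $\varpi$ for a uniformiser and $K$ for its field of fractions.

\begin{definition}
The field $k=\Q(\sqrt{-D})$ is adapted to $S$ if the following hold. The number $D\notin S$ is a prime with $D>3$, $D\equiv3\pmod4$ and $D\not\equiv1\pmod p$. The primes $p$ and $\ell$ are inert in $k$. Every other prime of $S$ is either split in $k$ or harmless.
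\end{definition}

There are infinitely many adapted fields. Fix one, and put $M=Fk$. Let $\G^-$ be the largest torsion-free anticyclotomic quotient of $A_{M,\{p\}}$. It has rank $[F:\Q]$. We write $\G_k^-$ for this group when $F=\Q$.

\subsection{Annihilation by theta elements}

Both $[F:\Q]$ and the number of primes of $F$ above $\ell$ are odd. So there is a totally definite quaternion algebra $\mathbb B$ over $F$ whose finite ramification is exactly above $\ell$. The curve $E$ gives a primitive $\Z$-valued eigenfunction $\mathbf f$ on the class set of an Eichler order of squarefree level, supported at the remaining primes above $N$.

Let $\mathcal H/M$ be a $p$-extension contained in a ring class field of conductor prime to $N$. Let $\mathcal D$ be a $\Z_p$-linear combination of Gross points of conductor prime to $N$ which is defined over $\mathcal H$. Put
\[
\theta=\sum_{\sigma\in\Gal(\mathcal H/M)}\mathbf f(\sigma\mathcal D)\sigma^{-1},\qquad\Theta=\theta\theta^\iota,
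\]
where $\iota$ inverts group elements.

\begin{proposition}\label{ann}
The element $\Theta$ annihilates the group of classes in $H^1(\mathcal H,E[p^\infty])$ which are ordinary above $p$, trivial above $N$ and unramified elsewhere.
\end{proposition}

\begin{proof}
We follow \cite{BD}, and refer to \cite[\S1]{Ne2} for the geometry of Shimura curves. We check that no multiplicity one statement and no condition on the ramification of $p$ is needed. It suffices to treat $E[p^n]$ for each $n$.

Let $\fl$ be a prime of $F$ which is inert in $M$ and prime to $pN$ and to the conductors, with $N\fl^2\not\equiv1\pmod p$ and $a_\fl\equiv\pm(N\fl+1)\pmod{p^n}$. Change the invariants of $\mathbb B$ at $\fl$ and at one real place, and let $\mathcal J$ be the Jacobian of the resulting Shimura curve.

By the theorem of \v Cerednik and Drinfeld, the vertices of the dual graph at $\fl$ form two copies of the class set. CM points reduce to Gross points, compatibly with the Galois action. All stabilisers have order prime to $p$, since $F$ does not contain $\Q(\mu_p)^+$. The function $(\mathbf f,\pm\mathbf f)$ is harmonic modulo $p^n$ and is not Eisenstein. So it defines a surjection from the component group $\mathcal C$ of $\mathcal J$ over $M_\fl$ onto $\Z/p^n$.

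Let $I$ be generated by $p^n$ and the $T_v-a_v$ for $v\nmid N\fl$, including $v\mid p$. By the Eichler--Shimura relation and \cite{BLR},
\[
T_p\mathcal J/I\cong E[p^n]\otimes Y
\]
with trivial Galois action on $Y$. The part of $H^1(I_\fl,T_p\mathcal J)$ on which Frobenius over $M_\fl$ is residually unipotent is $\mathcal C\otimes\Z_p$, because $N\fl^2\not\equiv1$. Hence $\mathcal C/I\cong Y$. So the surjection above defines an equivariant map $T_p\mathcal J\to E[p^n]$.

Lift $\mathcal D$ to a CM divisor. Make it of degree zero on each component by an operator $T_v-Nv-1$ which is a unit modulo $I$. Its Kummer image is a class $\kappa\in H^1(\mathcal H,E[p^n])$. This class is unramified outside $pN\fl$, and its residues above $\fl$ are the coefficients of $\theta$, up to a common unit.

For $v\mid p$ the operator $T_v$ is a unit modulo $I$. So the relevant summand of the $p$-divisible group of $\mathcal J$ is ordinary, and the image of $\kappa$ in the cohomology of $(T/T^+)/p^n$ is unramified. By (H1) that image is zero. Thus $\kappa$ is ordinary above $p$.

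Let $y$ be a class as in the statement. Global reciprocity for $\kappa$ and the conjugates of $y$ shows that $y'=\Theta y$ is trivial at all primes above $\fl$, for every $\fl$ as above.

Choose $\gamma_\pm\in G_F$ which agree on $\mathcal H$, are nontrivial on $M$, and act on $E[p^n]$ by $\pm\operatorname{diag}(1,2)$. Let $y''$ be the conjugate of $y'$ under $\gamma_\pm$. Apply the Chebotarev theorem to the elements $g\gamma_\pm$ with $g\in G_{\mathcal H(E[p^n])}$, and evaluate $y'$ at their squares. We find that $y'\pm y''$, restricted to $\mathcal H(E[p^n])$, takes values in the second coordinate line. Its image is stable under $SL_2(\Z/p^n)$, so it is zero. Restriction is injective because $-1\in SL_2(\Z/p^n)$. Hence $y'=0$.
\end{proof}

We apply this to the usual norm-compatible $p$-stabilisations of Gross points, which give $\Theta$ in a completed group ring. Let $\xi$ be a character whose conductor $\fc$ is divisible by every prime above $p$, and whose tame conductor $\fc^{(p)}$ is that of the Gross points. The formula of Waldspurger and Zhang \cite{Zh,CST} says that $\xi(\Theta)$ is a constant times
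\[
N\fc\prod_{v\mid p}\alpha_v^{-2\ord_v\fc}\cdot L(E/M,\xi,1).
\]
The local root numbers of $\xi$ above $p$ are constant, by the theorem of Fr\"ohlich and Queyrut. Hence
\begin{equation}\label{wald}
\xi(\Theta)=C\cdot N\fc^{(p)}\cdot L^*_{\{p\}}(\xi),
\end{equation}
with $C\neq0$ independent of $\xi$ and $\fc$.

\begin{lemma}\label{nonzero}
The images of $f_{M,S}$ and $\cL_{M,S}$ in $(\cO/\varpi)[[\G_k^-]]$ are nonzero.
\end{lemma}

\begin{proof}
By \eqref{power} and its analytic analogue we may take $F=\Q$. The Euler polynomials in $S\setminus\{p\}$ are nonzero modulo $p$ on $\G^-_k$. Indeed, split primes are finitely decomposed, and the other factors are units by (H2) and harmlessness.

Vatsal \cite{Va} proved that $\Theta$ is nonzero modulo $p$ on $\G_k^-$. By Proposition \ref{ann} and \eqref{pt}, the same holds for $f_{k,S}$. Pollack and Weston \cite{PW} show that with the period $\Omega_+\Omega_-$ the $\mu$-invariant of the anticyclotomic $L$-function is the sum of the Tamagawa exponents at the inert primes of $N$. This sum is zero by (H2).
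\end{proof}

\subsection{The Main Conjecture over $M$}

\begin{proposition}\label{slice}
Suppose that $F\neq\Q$. Let $\chi\neq1$ be a finite order character of $A_{F,S}$ whose field is totally ramified at a harmless prime. After twisting by $\chi$ and projecting to $R=\cO[[\G^-]]$, the element $f_{M,S}$ divides $\cL_{M,S}$.
\end{proposition}

\begin{proof}
We may replace $S$ by the set $\Sigma$ of places which lie above $p$ or ramify in $\chi$. Let $f\in R$ be the image of $f_{M,\Sigma}$ twisted by $\chi$. For $j$ modulo the order of $\chi$, let $\cL_j\in R$ be the image of $\cL_{M,\Sigma}$ twisted by $\chi^j$. By Lemma \ref{nonzero} all these are nonzero modulo $\varpi$.

We will also use
\[
b=\prod_{v\mid N,\ v\notin\Sigma}(Nv-a_v\delta_v)(Nv-a_v\delta_v^{-1}).
\]
Here $v$ runs over places of $M$, and $\delta_v$ is the value at $\Frob_v$ of the character under consideration. A fixed power of $p$ times $b$ annihilates the local cohomology at these places. As in Lemma \ref{nonzero}, $b$ is nonzero modulo $\varpi$.

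Let $f_0$ be an irreducible factor of $f$. It suffices to find a point $z$ with $f_0(z)=0$ such that $f$ divides $\cL_1$ in the completed local ring of $R[1/p]$ at $z$.

\emph{Step 1: the point.} Since $\G^-$ has rank at least two, there is $\gamma\in\G^-$, part of a basis, such that $\gamma-1$ does not divide $fb\prod_j\cL_j$ modulo $\varpi$. Let $\zeta$ generate the image of $\chi$, and put $P=1-\zeta\gamma$. Then $R/P$ is a power series ring in at least one variable, in which $b$ and the $\cL_j$ are nonzero. In this ring $f_0$ is a nonunit which is nonzero modulo $\varpi$. So it has a zero $z$, which we may take to be defined over $\cO$.

Let $\phi_z$ be the product of $\chi$ with the character $z$ of $\G^-$. Put
\[
X=H^1(C_\Sigma(\phi_z))\otimes K,\qquad Y=\Hom(H^2(C_\Sigma(\phi_z)),K).
\]
These are subspaces of the cohomology of $V_z=T\otimes\phi_z\otimes K$ and of $V_z^*(1)$. They have the same dimension $e$.

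\emph{Step 2: the auxiliary primes.} By Lemma \ref{aux} and the ramification of $\chi$, there is $\sigma\in G_M$ with the following properties. It is trivial on every $K_m$. It maps to $\gamma$ in $\G^-$, and $\chi(\sigma)=\zeta$. It acts on $T$ by $\left(\begin{smallmatrix}1&1\\0&1\end{smallmatrix}\right)$. Then $\phi_z(\sigma)=1$, so $V_z/(\sigma-1)$ and $V_z^*(1)/(\sigma-1)$ are lines. Evaluation at any element of $G_{\Omega'}\sigma$ therefore defines linear forms on $X$ and on $Y$.

By Lemma \ref{aux}(iii) and irreducibility, the values of a nonzero class on $G_{\Omega'}$ span the whole representation. So the elements of $G_{\Omega'}\sigma$ at which its evaluation vanishes lie in one coset of a subgroup of infinite index. Choosing them one at a time, we find $\sigma_1,\dots,\sigma_e\in G_{\Omega'}\sigma$ for which evaluation gives isomorphisms $X\cong K^e$ and $Y\cong K^e$.

For each $m$, choose primes $\q_1,\dots,\q_e$ of $M$ of degree one over distinct rational primes outside $S$. We require $\Frob_{\q_i}$ to agree with $\sigma_i$ on $K_m$, on $T/p^m$, on $\chi$, on $\G^-/p^m$, on $\phi_z$ modulo $p^m$, and on bases of $X$ and $Y$ modulo $p^m$.

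Take the homomorphism of Lemma \ref{aux}(i) for $\q_i$ and subtract its complex conjugate. This gives an anticyclotomic $\psi_i:G_M\to\Z/p^m$ which is totally ramified at $\q_i$ and $\bar\q_i$, and unramified elsewhere. Put
\[
R_m=R[[x_1,\dots,x_e]]/((1+x_i)^{p^m}-1).
\]
Let $\Psi_m$ be the tautological character of $\G^-$ times $\prod(1+x_i)^{\psi_i}$. Let $\Sigma_m$ be the union of $\Sigma$ and the places below the $\q_i$.

The complexes $C_{\Sigma_m}(\chi\Psi_m)$ are given by matrices of bounded size. By Remark \ref{rational}, the $L$-functions of the characters $\chi^j\Psi_m$ lie in $R_m$, for a ring $\cO$ independent of $m$. Let $F''$ be the field of $\chi$, and let $\Theta_m\in R_m$ be the image under $\Psi_m$ of the element $\Theta$ for $F''k$.

Lift all these objects to the compact ring $R_\infty=R[[x_1,\dots,x_e]]$ and pass to a convergent subsequence. We obtain a matrix $\Phi_\infty$ with determinant $f_\infty$, and elements $\cL_{j,\infty}$, $\Theta_\infty$ and $b_\infty$. We also obtain limits $\delta_i$ of the values of $\chi\Psi_m$ at Frobenius lifts for $\q_i$. Modulo $(x_1,\dots,x_e)$ we have $\delta_i\equiv\zeta\gamma$ and, up to a unit in the case of $f_\infty$,
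\begin{equation}\label{face}
f_\infty\equiv Q_1f,\qquad\cL_{j,\infty}\equiv Q_j\cL_j,\qquad Q_j=(1-\zeta^j\gamma)^{2e}(1-\zeta^j\gamma^{-1})^{2e}.
\end{equation}
Let $\hat R$ be the completed local ring of $R_\infty[1/p]$ at $(z,0)$. It is regular.

\emph{Step 3: the initial form of $f_\infty$ in $\hat R$ is a nonzero multiple of $x_1\cdots x_e$.} The local $H^2$ at $\q_i$ is the quotient of $R_m$ by $x_i$ and the Euler polynomial. That polynomial tends to $(1-\delta_i)^2$. So \eqref{pt} gives
\begin{equation}\label{fitt}
f_\infty\in\prod_{i=1}^e\big(x_i,(1-\delta_i)^2\big).
\end{equation}
Since $1-\delta_i$ vanishes at $(z,0)$, it is enough to show that $f_\infty(z;t,\dots,t)$ vanishes to order exactly $e$.

Specialise $R_m$ to $(\cO/p^m)[t]/(t^2)$ by $z$ and $x_i\mapsto t$. We claim that the group $\Sel^0_{\Sigma_m}$ for this specialisation has exponent bounded independently of $m$.

Put $W=(T\otimes\phi_z/p^m)^\vee(1)$ and $\psi=\sum\psi_i$. A class killed by $t$ comes from some $y\in H^1(M,W)$. Its restriction at $\q_i$ has the form $\psi\cup w_i$ with $w_i\in W^{\sigma_i}$. At the places of $\Sigma$ prime to $p$ the local cohomology has bounded exponent, because $\chi$ is ramified there. The same holds at $\bar\q_i$, where $\phi_z(\Frob)$ tends to $\zeta^2\neq1$. At all other places $y$ satisfies the dual local conditions.

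Reciprocity now shows that $\sum_i\langle x(\sigma_i),w_i\rangle$ has bounded order for every $x\in H^1(C_\Sigma(\phi_z))$. Since $X\cong K^e$, the $w_i$ have bounded order. So a bounded multiple of $y$ lies in $\Sel_\Sigma^0(\phi_z)$ and is trivial at every $\q_i$. Since $Y\cong K^e$, the order of $y$ is bounded. This proves the claim.

By \eqref{pt}, the specialised $H^2$ is thus an extension of $(\cO/p^m)^e$, on which $t$ acts as zero, by a group of bounded order. In the limit, $\coker\Phi_\infty$ has dimension $e$ over $K$ after specialisation to either $K[t]/(t)$ or $K[t]/(t^2)$. So over $K[[t]]$ it is $K^e$, as required.

\emph{Step 4: conclusion.} Let $g$ be an irreducible factor of $f_\infty$ in $\hat R$. By Step 3 it is a simple factor, and its initial form is a product of some of the $x_i$. Choose one such $i$. The linear terms of $x_1,\dots,x_e$ and $1-\delta_i$ are independent. So $(x_i,1-\delta_i)$ is a prime ideal which contains no other factor of $f_\infty$. By \eqref{fitt} it contains $g$. Hence
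\begin{equation}\label{contain}
g\in(x_1,\dots,x_e,P).
\end{equation}

Restriction from $M$ to $F''k$ is injective on $\Sel^0$. So Proposition \ref{ann}, applied to $F''$, shows that a fixed power of $p$ times $b\Theta_m$ annihilates $\Sel^0_{\Sigma_m}(\chi\Psi_m)$. The local terms in \eqref{pt} at $\Sigma$ and at the $\bar\q_i$ are killed by elements whose limits are units of $\hat R$. Therefore the ideal
\[
b_\infty\Theta_\infty\prod_i\big(x_i,(1-\delta_i)^2\big)
\]
annihilates $\coker\Phi_\infty\otimes\hat R$, and so it is contained in $(g)$. The ideals in the product have height two. So $g$ divides $b_\infty\Theta_\infty$.

By \eqref{wald} for $F''$ and Artin formalism, $\Theta_\infty$ divides $\prod_j\cL_{j,\infty}$ in $R_\infty[1/p]$. To see this, compare values at the Zariski dense set of torsion points which are ramified above $p$ and have all $x_i\ne0$. There the quotient is a constant times the Euler polynomials in $\Sigma$, because $N\fc^{(p)}$ tends to $1$.

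By \eqref{face} and Step 1, the ideal in \eqref{contain} contains neither $b_\infty$ nor $\cL_{j,\infty}$ for $j\neq\pm1$. So $g$ divides $\cL_{1,\infty}\cL_{-1,\infty}$.

These two factors differ by a nonzero constant. Indeed, complex conjugation gives $L^*(\chi^{-1}\xi)=L^*(\chi^{-1}\xi^{-1})$ for anticyclotomic $\xi$. The functional equation relates this to $L^*(\chi\xi)$ through the product of the root numbers away from $p$. On the dense set just used, that product is independent of $\xi$ and $m$; each pair $\q_i,\bar\q_i$ contributes $\zeta^4$.

So every $g$ divides $\cL_{1,\infty}$, and $f_\infty$ divides $\cL_{1,\infty}$ in $\hat R$. Put $x=0$ and cancel $Q_1\neq0$. Then $f$ divides $\cL_1$ at $z$.
\end{proof}

\begin{proposition}\label{overM}
Suppose that $F\neq\Q$. The images of $f_{M,S}$ and $\cL_{M,S}$ in $\cO[[A_{F,S}\times\G^-]]$ differ by a unit.
\end{proposition}

\begin{proof}
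By Lemma \ref{nonzero} we can perform Weierstrass division by $f_{M,S}$ in the variable belonging to $\G_k^-$. Let $\chi$ be a character of $A_{F,S}$ of order $p^n$. For $m>n$, take a character $\psi$ of order $p^m$ as in Lemma \ref{aux}(i), ramified at one new harmless prime. Adding that prime to $S$ changes both elements by units.

By Proposition \ref{slice}, the remainder of the division vanishes at $\chi\psi^j$ whenever $\psi^j$ has order greater than $p^n$. An element of a group ring of $\Z/p^m$ which vanishes at all such characters has augmentation divisible by $p^{m-n}$. Letting $m$ grow, we see that the remainder vanishes at $\chi$. So $f_{M,S}$ divides $\cL_{M,S}$.

It remains to compare the orders of vanishing modulo $\varpi$ on $\G^-_k$. By \eqref{power} they are $[F:\Q]$ times the corresponding orders for $k$. So it suffices to treat a single field $F\ne\Q$, and we take the first layer of $\Q^{cyc}$. For this field the quotient has unit image on $\G$. This follows from Theorem \ref{ksu} for $E$ and for its twist by $k$, whose $p$-adic $L$-functions are nonzero. Hence the quotient is a unit.
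\end{proof}

\subsection{Descent to $F$}

\begin{theorem}\label{overF}
For every $p$-field $F$ unramified outside $S$, there is a unit $u_{F,S}\in\cO[[A_{F,S}]]^\times$ with $\cL_{F,S}=u_{F,S}f_{F,S}$.
\end{theorem}

\begin{proof}
By Theorem \ref{ksu}, (H3) and \eqref{power}, both elements have the same finite Weierstrass degree in the cyclotomic variable. So it is enough to show that one of them divides the other. By Weierstrass division this can be checked after inverting $p$, on the line of cyclotomic twists of each finite order character $\chi$. For $F=\Q$ it is Kato's divisibility for the twists of $E$ \cite[Theorem 17.4]{Kato}.

Let $F\neq\Q$, and let $\phi$ be a point on the line of $\chi$. We show that $\cL$ divides $f$ at $\phi$. Replace $S$ by the set $\Sigma$ of places which lie above $p$ or ramify in $\chi$. Choose two distinct adapted fields, with quadratic characters $\ve$ and $\ve'$.

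Let $\sigma_1,\dots,\sigma_r\in G_\Omega$ act on $T$ by $\operatorname{diag}(2,\frac12)$. For each $m$ choose primes of degree one whose Frobenius elements approximate the $\sigma_i$ to precision $p^m$. They are harmless. Let $\psi_i:G_F\to\Z/p^m$ be the homomorphisms of Lemma \ref{aux}(i), and twist by $\prod(1+x_i)^{\psi_i}$.

Write $f^\eta$ for the determinant of the complex twisted also by $\eta\in\{\ve,\ve'\}$. Put the anticyclotomic variables equal to zero in Proposition \ref{overM}. This shows that the twisted $L$-function divides both $ff^\ve$ and $ff^{\ve'}$. Replace it by the associated distinguished polynomial, which has fixed degree.

We may assume that this polynomial has coefficients in a ring $\cO$ independent of $m$. Indeed, by Remark \ref{rational} an automorphism of the new roots of unity only multiplies the $L$-function by a group element. So we can pass to a limit as before. We find that $\cL_\infty$ divides $f_\infty f_\infty^\ve$ and $f_\infty f_\infty^{\ve'}$.

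Suppose that $f^\ve_\infty$ and $f^{\ve'}_\infty$ are coprime in the completed local ring at $(\phi,0)$. Then $\cL_\infty$ divides $f_\infty$ there, and putting $x=0$ finishes the proof. It remains to choose the $\sigma_i$ so that this holds.

Let $X_\eta$ and $Y_\eta$ be the spaces attached to $V_\eta=T\otimes\phi\eta\otimes K$ as in Step 1 above, of dimension $e_\eta$. The derivative of the matrix with respect to $x_i$ induces a bilinear form $\beta_\eta(\sigma_i)$ on $X_\eta\times Y_\eta$. At the point $\phi$, the series $f_\infty^\eta$ in the $x_i$ begins in degree $e_\eta$ with
\[
\det\Big(\sum_ix_i\beta_\eta(\sigma_i)\Big),
\]
up to a nonzero constant.

The form $\beta_\eta(\sigma_i)$ is the limit of the Bockstein, or height, pairings of the $\psi_i$. It is computed by the usual local formula \cite[\S11.3]{Ne1}. For $x\in X_\eta$ and $y\in Y_\eta$, the class $x\cup y\in H^2(G_{F,S},K(1))$ is locally trivial and hence zero. Write $x\cup y=dw$. The pairing is a sum of local symbols of $\psi_i$, and those above $S$ vanish because $\psi_i$ is locally trivial there. The symbol at the ramified prime gives, up to a common unit,
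\[
\beta_\eta(\sigma)(x,y)=w(\sigma)-\big\langle(\sigma-1)^{-1}x(\sigma),\,y(\sigma)\big\rangle .
\]
If we multiply $\sigma$ by the commutator of $g_1,g_2\in G_{\Omega'}$, this changes by
\begin{equation}\label{comm}
\pm\big(\langle x(g_1),y(g_2)\rangle-\langle x(g_2),y(g_1)\rangle\big).
\end{equation}

The image of $G_{\Omega'}$ spans a Galois submodule of
\[
\bigoplus_\eta\Hom(X_\eta,V_\eta)\oplus\Hom(Y_\eta,V_\eta^*(1)).
\]
The irreducible constituents for $\ve$ are different from those for $\ve'$. By Lemma \ref{aux}(iii), the submodule is everything if $\phi\ne1$. If $\phi=1$, then $X_\eta=Y_\eta$ and the submodule is the sum of the two diagonals.

So the expressions \eqref{comm} span all pairs of bilinear forms if $\phi\neq1$, and all pairs of symmetric forms if $\phi=1$. We can therefore choose the $\sigma_i$ with the following property. One linear combination of the pairs $(\beta_\ve(\sigma_i),\beta_{\ve'}(\sigma_i))$ is nondegenerate in the first entry and zero in the second, and another is the reverse.

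On the corresponding plane, with coordinates $t$ and $t'$, the initial forms of $f_\infty^\ve$ and $f_\infty^{\ve'}$ are nonzero multiples of $t^{e_\ve}$ and $t'^{\,e_{\ve'}}$. So the two elements are coprime.
\end{proof}

\section{Proof of the Main Conjecture}

\begin{proof}[Proof of Theorem \ref{main}]
The matrix $\Phi_S$ presents $X_S$, and its determinant over $\F_p[[\G]]$ is nonzero. By Nakayama's lemma $X_S$ is finitely generated over $\Z_p[[H]]$. So $\Phi_S$ is invertible over the localisation at $\mathfrak S$. It follows that $X_S$ has projective dimension at most one and that $\partial[\Phi_S]=[X_S]$.

Each $f_{F,S}$ is not a zero divisor. So the units $u_{F,S}$ of Theorem \ref{overF} are unique, and they have coefficients in the unramified ring $\cO$ of Theorem \ref{analytic}. By Remark \ref{rational} this ring depends only on $S$ and $\ve_0$.

Every irreducible Artin representation of $\cG_S$ is monomial. Put $u_S(\Ind\chi)=\chi(u_{F,S})$ and extend multiplicatively. This is well defined. Indeed, all but finitely many twists of $\rho$ by finite order characters of $\G$ have $\det\rho(\Phi_S)\neq0$. At these twists the value is $L^*_S(\rho)/\det\rho(\Phi_S)$, and these values determine the power series in the twist. Thus
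\begin{equation}\label{last}
L^*_S(\rho)=u_S(\rho)\det\rho(\Phi_S)\qquad\text{for all }\rho .
\end{equation}

The elements $\cL_{F,S}$ satisfy the congruence (C2) by Theorem \ref{analytic}(ii), provided $S$ contains the primes ramified in $\ve_0$. The elements $f_{F,S}$ satisfy it by Lemma \ref{wall}. By Lemma \ref{cancel} so do the units $u_{F,S}$. So for such $S$, the family $u_S$ is coherent on each finite quotient of $\cG_S$.

Now let $\bar G$ be a finite quotient of $G$. The group $\bar G'$ given by Theorem \ref{k1} is a quotient of $\cG_{S'}$ for some large $S'\supset S$. Over $\Z_p[[G]]$, the complexes for $S$ and $S'$ differ by the local complexes at the new primes, whose determinants are the Euler polynomials. So $u_S/u_{S'}$ is the determinant of a unit of $\Z_p[[G]]$.

Theorem \ref{k1} now shows that $u_S$ is the determinant of a unit of $\cO[\bar G]$. For each $\bar G$ the set of such units is compact and nonempty. Hence $u_S$ is the determinant of some $x\in\cO[[G]]^\times$.

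Put $\cL_E=[x][\Phi_S]$. Then $\partial(\cL_E)=[X_S\otimes\cO]$. By \eqref{last}, $\cL_E(\rho)=L_S^*(\rho)$ for every Artin representation $\rho$ of $G$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor}]
For (i), project Theorem \ref{overF} to $\Gal(F^{cyc}/F)$ and cancel the Euler polynomials. Part (ii) follows from (i) and the Euler characteristic formula \cite[Theorem 4.1]{Gr}. For (iii), the Euler polynomials and the factor at $p$ are nonzero at Artin representations. So \eqref{last} shows that $L(E,\rho,1)\ne0$ exactly when $H^1(C_S(\rho))\otimes\Q=0$, and this space is the Bloch--Kato Selmer group.
\end{proof}

\section{Examples}

(1) Take $E=X_0(11)$, $p=13$ and $\ell=11$. Then $a_{13}=4$ and $\ord_{11}(j_E)=-5$, so (H1) and (H2) hold. The algebraic parts of the central values of $E$ and of its twist by $\Q(\sqrt{-3})$ are $1/5$ and $1$. Both $13$-adic $L$-functions are therefore units, and (H3) holds. So the Main Conjecture is true for $X_0(11)$ over every admissible pro-$13$ extension of $\Q$.

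(2) Let $q_1,\dots,q_r$ be primes congruent to $1$ modulo $p$ but not modulo $p^2$. Consider the maximal pro-$p$ extension of $\Q$ unramified outside $p,q_1,\dots,q_r$. Its Galois group over $\Q^{cyc}$ is a free pro-$p$ group of rank $r$. For $r=1$ this field is itself admissible, with nonabelian group $\Z_p\rtimes\Z_p$. For general $r$, the lower central series gives admissible extensions in which $H$ is free nilpotent of rank $r$ and of any class. Theorem \ref{main} applies to all of them.

\end{document}
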